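\documentclass[11pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\ep}{\epsilon}
\newcommand{\m}{\,\mathrm{d}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\sR}{\mathsf{R}}

\title{The Debye--H\"uckel--Onsager law and the Dean--Kawasaki model\\ for slender inertial particles in three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A dilute symmetric electrolyte, made of inertial Langevin particles of finite size with Coulomb interaction, is analysed in three dimensions, uniformly in the volume. Two predictions of the Dean--Kawasaki model are proved for this system. Firstly, the conductivity obeys the Debye--H\"uckel--Onsager limiting law: the conductivity per particle decreases like the square root of the concentration, with Onsager's coefficient and a remainder which is almost linear in the concentration. For over-damped particles coupled through a Stokes solvent, the electrophoretic term of the law is obtained as well. Secondly, the equilibrium density fluctuations of the inertial particles converge, on the Debye scale, to the linearised over-damped Dean--Kawasaki equation. No closure, overlap of particles, or smallness of the charges is assumed. The proofs rest on an explicit divergence-free flow on configuration space, two-sided variational bounds, and moment inequalities from the sine-Gordon transformation.
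\end{abstract}

\section{Introduction}

Fluctuating hydrodynamics replaces a system of many particles by a stochastic PDE for a few densities. For diffusing particles, this PDE is the Dean--Kawasaki model~\cite{Dean,Kawasaki}. Taken literally, it has no solutions besides empirical measures~\cite{KLvR}, so it is regularised or linearised before use. The central mathematical question is whether the predictions obtained in this way are true for the particles.

For second-order Langevin particles of width $\ep$, Cornalba, Shardlow and Zimmer proposed the Regularised Inertial Dean--Kawasaki (RIDK) model~\cite{CSZ19,CSZ20}, whose derivation uses a local-equilibrium closure. They proved well-posedness with high probability in $d$ dimensions when $N\ep^\theta=1$ with $\theta>2d$, which forces the $N$ particles to overlap~\cite{CSZ21}. Thinner particles, the over-damped limit and long times are raised there as open problems. Solution theories for related equations are now available~\cite{FG,HWZ,Ji}, and over-damped models have been compared with particles to high accuracy~\cite{CF,CFIR,DJP,DDP}. These comparisons treat independent particles or smooth mean-field forces, on a fixed torus and a bounded time interval.

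In applications, the model is used well outside this range~\cite{Illien}. The particles do not overlap, their collisions are not weak, the volume is macroscopic, and the quantities of interest are transport coefficients, which involve infinite times. The standard test case is the conductivity of an electrolyte. Kohlrausch observed that the conductivity per ion falls off like the square root of the concentration. Debye and H\"uckel~\cite{DH} attributed this to the screening cloud around each ion, and Onsager~\cite{Onsager} found the coefficient by closing the hierarchy of correlation functions. The Dean--Kawasaki model yields the same coefficient~\cite{DD,PNBDG}. All these derivations are formal.

In this paper, we prove the limiting law for symmetric electrolytes, and we derive the linearised Dean--Kawasaki equation from the same inertial particles. To the best of our knowledge, the Debye--H\"uckel--Onsager law has not previously been proved for any particle system.

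\subsection{Setting and main results}

We work on the torus $\T=(\R/L\mathbb{Z})^3$, in units where the temperature, the mass and the elementary charge equal one. Particle $i$ has position $q_i\in\T$, momentum $p_i\in\R^3$ and charge $z_i\in\{+1,-1\}$. As in~\cite{CSZ21}, its spatial extent is described by a kernel $w_\ep$; we take the periodised Gaussian of covariance $\ep^2I$. The Coulomb interaction $U$ of two such charge clouds has Fourier coefficients
\[
\hat U(k)=4\pi\ell\,\frac{e^{-\ep^2|k|^2}}{|k|^2}\quad\text{for }k\in\tfrac{2\pi}{L}\mathbb{Z}^3\setminus\{0\},\qquad \hat U(0)=0,
\]
where $\ell>0$ is the Bjerrum length. The energy is $H=\sum_{i<j}z_iz_jU(q_i-q_j)$, and the particles obey
\begin{equation}\label{eq:inertial}
\dot q_i=p_i,\qquad \dot p_i=-\gamma_{z_i}p_i-\nabla_iH+\sqrt{2\gamma_{z_i}}\,\dot\beta_i,\qquad i=1,\dots,N.
\end{equation}
Here $\gamma_\pm>0$, $\nabla_i=\nabla_{q_i}$, and the $\beta_i$ are independent Brownian motions. An isolated particle has diffusivity $D_\pm=1/\gamma_\pm$.

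The classical law has a second term, caused by the motion of the solvent. To capture it, we also consider Brownian dynamics in a Stokes fluid of viscosity $\eta$, in the form used in~\cite{DFV}:
\begin{equation}\label{eq:solvent}
\dot q=-M\nabla H+\sqrt{2M}\,\dot\beta,\qquad M_{ij}=\gamma_{z_i}^{-1}\delta_{ij}I+\sR(q_i-q_j),\qquad \hat\sR(k)=\frac{\hat U(k)}{4\pi\ell\eta}\,P^\perp_k .
\end{equation}
Here $P_k=k\otimes k/|k|^2$ and $P_k^\perp=I-P_k$, so that $\sR$ is the Oseen tensor smeared twice with $w_\ep$. For this model, an isolated particle in infinite volume has diffusivity $D_\pm=1/\gamma_\pm+1/(6\pi^{3/2}\eta\ep)$. In both models we put $\bar D=(D_++D_-)/2$.

The system starts in grand canonical equilibrium with activity $\zeta$. That is, $(N,z,q)$ has law proportional to $(\zeta^N/N!)\,e^{-H}\m q$, and the momenta are independent standard Gaussians. We define the concentration and the inverse Debye length by
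\[
\rho=L^{-3}\,\E N,\qquad \kappa=(4\pi\ell\rho_0)^{1/2},\qquad \rho_0=2\zeta .
\]
Lemma~\ref{lem:apriori} gives $\rho=\rho_0(1+O(\kappa))$, so $\kappa$ may equally be read as $(4\pi\ell\rho)^{1/2}$ in Theorem~\ref{thm:main}. Let $e$ be a coordinate unit vector. The conductivity is
\begin{equation}\label{eq:sigma}
\sigma=L^{-3}\,\E\Sigma,\qquad \Sigma=\lim_{t\to\infty}\frac1{2t}\,\E\Big[\Big(\sum_iz_i\,e\cdot(q_i(t)-q_i(0))\Big)^2\,\Big|\,N,z\Big],
\end{equation}
where trajectories are lifted to $\R^3$. By the Einstein relation (see~\cite{Rodenhausen}), this is the linear response of the electric current to a constant field.

\begin{theorem}[Debye--H\"uckel--Onsager law]\label{thm:main}
Fix any positive values of $\ell,\ep,\gamma_+,\gamma_-,\eta$.
\begin{enumerate}
\item[(i)] For the inertial system~\eqref{eq:inertial} and every $\delta>0$, there is $C$ such that, for all $\kappa\le1/2$ and all $L\ge1/\kappa$,
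\[
\Big|\frac\sigma\rho-\bar D\Big(1-\frac{2-\sqrt2}{6}\,\ell\kappa\Big)\Big|\le C\Big(\kappa^{2-\delta}+\frac1L\Big).
\]
\item[(ii)] For the system with solvent~\eqref{eq:solvent}, as $\kappa\to0$ and $\kappa L\to\infty$ at arbitrary relative rates,
\[
\frac\sigma\rho=\bar D\Big(1-\frac{2-\sqrt2}{6}\,\ell\kappa\Big)-\frac{\kappa}{6\pi\eta}+o(\kappa).
\]
\end{enumerate}
\end{theorem}

In particular, the limits may be taken in the physical order: first $t\to\infty$, then $L\to\infty$ (as an upper or lower limit), and then $\rho\to0$. The two corrections in (ii) are the classical relaxation and electrophoretic terms.

The second result identifies the fluctuation fields. Let $n=\rho_0\kappa^{-3}=(4\pi\ell\kappa)^{-1}$, which is asymptotically the number of particles in a Debye volume. For a Schwartz function $g$ on $\R^3$, let $g_\kappa$ be the periodisation of $g(\kappa\,\cdot)$, and set
\[
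\xi^{z,\kappa}_t(g)=n^{-1/2}\Big(\sum_{i:\,z_i=z}g_\kappa\big(q_i(t/\kappa^2)\big)-\frac\rho2\int_\T g_\kappa\Big),\qquad z=\pm .
\]

\begin{theorem}[Dean--Kawasaki fluctuations]\label{thm:fluct}
Consider the inertial system~\eqref{eq:inertial} with $\ell,\ep,\gamma_\pm$ fixed. As $\kappa\to0$ and $\kappa L\to\infty$, the finite-dimensional distributions of $(\xi^{+,\kappa},\xi^{-,\kappa})$ converge to those of the stationary Gaussian solution~\eqref{eq:stationary} of
\begin{equation}\label{eq:linDK}
\partial_t\xi^z=D_z\Big(\Delta\xi^z-\frac z2(\xi^+-\xi^-)\Big)-\sqrt{D_z}\,\nabla\cdot\dot{\mathcal W}^z\qquad\text{on }\R^3,
\end{equation}
where $\dot{\mathcal W}^\pm$ are independent vector-valued space-time white noises.
\end{theorem}

The main obstacle in Theorem~\ref{thm:main} is the absence of a spectral gap in large volume. The Dean--Kawasaki model suggests an approximate solution of the Poisson equation behind~\eqref{eq:sigma}. However, a small residual does not by itself give a small error after integration over infinite time. We avoid estimating the residual. The proof has three blocks, developed in Section~\ref{s:tech}.

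Firstly, any gradient field bounds $\sigma$ from above, and any vector field which is divergence-free for the Gibbs measure bounds it from below (Subsection~\ref{ss:var}). Secondly, low moments of the charge and number densities are computed uniformly in $L$, without a cluster expansion (Subsection~\ref{ss:static}). Thirdly, we construct an \emph{exactly} divergence-free field which nearly coincides with the gradient field suggested by the Dean--Kawasaki model (Subsection~\ref{ss:flow}). This construction is the main new idea. The field moves single particles and pairs of like charges, with the other particles frozen, at a speed equal to the inverse of their Boltzmann weight. These weights reproduce the collective screening.

\begin{rem}
Take $L\asymp1/\kappa$ and rescale space and time by $L$. Then~\eqref{eq:inertial} becomes a two-species version of the system in~\cite{CSZ21}, with a Coulomb force of strength $1/N$, friction of order $N$, and particle width of order $1/N$. This corresponds to $\theta=1$, to be compared with $\theta>6$. For every $L$, the volume fraction $\rho\ep^3$ tends to zero. The energy of a close pair, of order $\ell/\ep$, is fixed and may be large.
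\end{rem}

\begin{rem}
The formal theory predicts a next term of order $\kappa^2\log\kappa$~\cite{FO}. We therefore expect that the exponent $2$ in Theorem~\ref{thm:main}(i) cannot be increased.
\end{rem}

\subsection{Comparison with earlier results and open problems}

The \emph{equilibrium} theory of Debye and H\"uckel has long been rigorous. Brydges and Federbush proved screening~\cite{BF}, and Kennedy proved asymptotic exactness of the theory for charge-symmetric systems~\cite{Kennedy}; see the review~\cite{BM}. Our a priori bounds use the positivity of the sine-Gordon measure under charge symmetry, as do Fr\"ohlich and Park~\cite{FP} and Kennedy. These works do not address transport.

For short-range forces, equilibrium fluctuations were derived by Spohn~\cite{Spohn} for Brownian particles, and by Olla and Tremoulet~\cite{OT} for inertial ones. For a class of finite-range models, the diffusion matrix is a smooth function of the density~\cite{GGMN}. The square root in Theorem~\ref{thm:main} is instead a collective effect of a diverging number $n$ of particles. Pairing a gradient with a divergence-free field is the hypercircle method of Prager and Synge~\cite{PS}. The comparison of inertial and over-damped diffusivities appears, for one particle in a periodic potential, in~\cite{HP}.

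Theorem~\ref{thm:fluct} shows that the approximations leading to RIDK, followed by the over-damped limit, give the correct Gaussian fluctuations for slender particles at equilibrium. Theorem~\ref{thm:main} shows that the leading effect of the nonlinearity on the conductivity is also predicted correctly. We do not prove an over-damped limit for the nonlinear RIDK equation itself. Unequal valences and hard cores are not covered, as they would need a substitute for Lemma~\ref{lem:apriori}. The response to a field of finite strength also remains open, since the steady state is then not a Gibbs measure.

\subsection{Basic notation}\label{ss:notation}

Throughout, $\kappa\le1/2$ and $L\ge1/\kappa$. Constants $C$, and those in $O(\cdot)$, do not depend on $\kappa$, $L$, or spatial points. We write $A\lesssim B$, or $A=\cO(B)$, if $|A|\le C(\delta)\kappa^{-\delta}B$ for every $\delta>0$. We set
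\[
\hat g(k)=\int_\T g(y)e^{-\mathrm ik\cdot y}\m y,\qquad \int_*=L^{-3}\sum_{k\ne0},\qquad a(k)=\rho_0\hat U(k).
\]

\emph{Configurations.} A configuration is a finite set $X$ of points $x_j=(q_j,z_j)$. Its charge statistic, centred number statistic and potential are
\[
Q(g)=\sum_jz_jg(q_j),\qquad \cN(g)=\sum_jg(q_j)-\rho\int g,\qquad \Phi(y)=\sum_jz_jU(y-q_j).
\]
We write $\Phi_j$ and $\nabla\Phi_j$ for the potential of $X\setminus x_j$ and its gradient, evaluated at $q_j$. The law of $X$ is invariant under translations and under reversal of all charges; the latter changes the sign of $Q$ and $\Phi$ and preserves $\cN$. For $x=(y,z)$, let $\int\m x=\sum_z\int_\T\m y$. The definition of the ensemble gives the Georgii--Nguyen--Zessin formula~\cite{NZ}
\begin{equation}\label{eq:gnz}
\E\sum_{\substack{x_1,\dots,x_m\in X\\ \text{distinct}}}F(x_1,\dots,x_m;X\setminus\{x_1,\dots,x_m\})=\zeta^m\!\int\E\big[W_{x_1\dots x_m}F(x_1,\dots,x_m;X)\big]\m x_1\cdots\m x_m,
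\end{equation}
where $W_{x_1\dots x_m}=\exp\big(-\sum_rz_r\Phi(y_r)-\sum_{r<s}z_rz_sU(y_r-y_s)\big)$. In particular $\rho=\rho_0\E e^{-\Phi(0)}$. The configuration seen from particle $i$ is $X^{(i)}=\{(q_j-q_i,z_iz_j):j\ne i\}$. For either sign $z$,
\begin{equation}\label{eq:palm}
L^{-3}\,\E\sum_{i:\,z_i=z}F(X^{(i)})=\frac\rho2\,\E_0F,\qquad \E_0F:=\frac{\rho_0}{\rho}\,\E\big[e^{-\Phi(0)}F(X)\big].
\end{equation}

\emph{Sizes of random variables.} A functional $F$ is \emph{tame} if $\|F(X\cup\{x_1,\dots,x_m\})\|_{L^p}\lesssim1$ for all finite $p$ and all $m\ge0$, uniformly in the added points and in any spatial parameters. We write $F=\cO_p(\kappa^s)$ if $F$ is tame and $\|F\|_{L^p}\lesssim\kappa^s$. Multiplication by a tame $G$ preserves $\cO_p(\kappa^s)$, because
\[
\|GF\|_{L^p}\le\|F\|_{L^p}^{1-t}\,\big\|G|F|^t\big\|_{L^{p/t}}\qquad\text{for every }t\in(0,1).
\]
We use this fact without further comment.

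\emph{Kernels.} Let $\omega(y)=\kappa+(1+|y|)^{-1}$, where $|y|$ is the distance to $0$ in $\T$. A real function $g$ with $|g|\le C\omega$ is called
\begin{itemize}
\item a \emph{Coulomb kernel} if $\hat g(0)=0$ and $|\hat g(k)|\le C|k|^{-2}e^{-\ep^2|k|^2/2}$;
\item a \emph{short kernel} if $\rho_0\|g\|_1\lesssim1$.
\end{itemize}
Vectors and matrices are treated componentwise. The screened version $g^{\mathrm s}$ of $g$ has Fourier coefficients $\hat g/(1+a)$. Every short kernel satisfies
\begin{equation}\label{eq:short}
\sup_{y'}\ \rho_0\int|g(y)|\,\omega(y-y')^m\m y\lesssim\kappa^m,\qquad m=0,1,2.
\end{equation}
This bound, and the classification of the particular kernels used below, are proved in Appendix~\ref{app:b}.

\section{Derivation of the limiting law from RIDK}

This section is formal and is not used in the proofs. It follows~\cite{CSZ21,DD}. The closure of~\cite{CSZ21}, applied to each species in~\eqref{eq:inertial}, gives
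\begin{align*}
\partial_t\rho^z&=-\nabla\cdot j^z,\\
\partial_tj^z&=-\gamma_zj^z-\nabla\rho^z-z\rho^z\,\nabla U*(\rho^+-\rho^-)+\sqrt{2\gamma_z\rho^z}\;w_\ep*\dot{\mathcal W}^z .
\end{align*}
On lengths $1/\kappa$ and times $1/\kappa^2$, the term $\partial_tj^z$ is smaller than the friction by a factor $\kappa^2$, and the smoothing of the noise is negligible. Dropping both leaves the over-damped Dean--Kawasaki model. Inserting $\rho^z=\rho_0(\frac12+n^{-1/2}\xi^z)$ and linearising gives~\eqref{eq:linDK}.

Let $D_+=D_-=D$ for simplicity. In the linearised model, the $k$th mode of $\rho^++\rho^-$ has spectral density $\rho_0$ and decays at rate $D|k|^2$. The $k$th mode of $\rho^+-\rho^-$ has spectral density $\rho_0/(1+a)$ and decays at rate $D|k|^2(1+a)$. The drift of the total electric current is $-DF$, where $F=\int(\rho^++\rho^-)\,e\cdot\nabla U*(\rho^+-\rho^-)$ is quadratic in the fluctuations. Evaluating its autocorrelation with the Gaussian fields yields
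\[
\sigma\approx D\rho-\frac{D^2}{L^3}\int_0^\infty\E[F_0F_t]\m t\approx D\rho\,(1-\mathcal R),\qquad \mathcal R:=\frac{\rho_0}3\int_*\frac{\hat U^2}{(1+a)(2+a)} .
\]
By Lemma~\ref{lem:sums}, $\mathcal R=\frac{2-\sqrt2}6\,\ell\kappa+O(\kappa^2+1/L)$.

\section{Main technical results for the proof of Theorem~\ref{thm:main}}\label{s:tech}

\subsection{Two-sided variational bounds}\label{ss:var}

In this subsection $N$ and the charges are fixed, and $\langle\cdot,\cdot\rangle$ is the $L^2$-product of the corresponding Gibbs measure. For~\eqref{eq:inertial} we set $M=\mathrm{diag}(\gamma_{z_i}^{-1}I)$. We write $\|Y\|_M^2=\langle Y,MY\rangle$ and $ze=(z_ie)_{i\le N}$. A smooth vector field $\cJ$ on $\T^N$ is a \emph{flow} if $\nabla\cdot(e^{-H}\cJ)=0$.

\begin{lemma}\label{lem:var}
Let $Y=ze+\nabla f$ with $f\in C^\infty(\T^N)$, and let $\cJ$ be a flow. For the system~\eqref{eq:inertial},
\[
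0\le\|Y\|_M^2-\Sigma\le\|\cJ-MY\|^2_{M^{-1}}+\sum_{i,l}\gamma_{z_i}^{-1}\|\nabla_l\cJ_i\|^2 .
\]
For the system~\eqref{eq:solvent}, the same holds without the last sum.
\end{lemma}

\begin{proof}
Flows are orthogonal to gradients. Hence
\begin{equation}\label{eq:hyper}
2\langle\cJ,ze\rangle-\|\cJ\|_{M^{-1}}^2=\|Y\|_M^2-\|\cJ-MY\|^2_{M^{-1}} .
\end{equation}

\emph{Step 1: the system with solvent.} As $M$ is divergence-free, the generator is $e^H\nabla\cdot(e^{-H}M\nabla)$. For such a uniformly elliptic periodic diffusion, the limit~\eqref{eq:sigma} exists and equals $\min_f\|ze+\nabla f\|_M^2$; see~\cite{PavSt}. This is the first inequality. If $Y_*$ is the minimising field, then $2\langle\cJ,ze\rangle=2\langle\cJ,Y_*\rangle\le\Sigma+\|\cJ\|_{M^{-1}}^2$. The second inequality follows from~\eqref{eq:hyper}.

\emph{Step 2: the inertial system.} The generator is $\mathcal L=\mathcal A+\mathcal S$, where
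\[
\mathcal A=p\cdot\nabla_q-\nabla H\cdot\nabla_p,\qquad \mathcal S=\sum_i\gamma_{z_i}(\Delta_{p_i}-p_i\cdot\nabla_{p_i})
\]
are antisymmetric and symmetric, respectively. The process is hypoelliptic, and geometrically ergodic in polynomially weighted supremum norms~\cite{Wu,LS}. Thus $-\mathcal L\psi=ze\cdot p$ has a smooth solution of polynomial growth. With a cut-off in $p$, integration by parts shows that $\nabla_p\psi\in L^2$, and It\^o's formula then gives
\[
\Sigma=\sum_i\gamma_{z_i}\|\nabla_{p_i}\psi\|^2=\langle ze\cdot p,\psi\rangle=\langle ze,\nabla_p\psi\rangle .
\]
Moreover, for $v$ smooth in $q$ and polynomial in $p$,
\begin{equation}\label{eq:weak}
\langle v,ze\cdot p\rangle=\langle\mathcal Av,\psi\rangle+\sum_i\gamma_{z_i}\langle\nabla_{p_i}v,\nabla_{p_i}\psi\rangle .
\end{equation}
Taking $v=f$ gives $\langle\nabla f,\nabla_p\psi\rangle=0$. Therefore $\Sigma=\langle Y,\nabla_p\psi\rangle\le\|Y\|_M\Sigma^{1/2}$, which is the first inequality.

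For any smooth field $Z$ on $\T^N$,
\begin{equation}\label{eq:AZ}
\mathcal A(Z\cdot p)=(p\otimes p-I):\nabla Z+e^H\nabla\cdot(e^{-H}Z).
\end{equation}
Take $v=\cJ\cdot p$ in~\eqref{eq:weak} and integrate by parts in $p$. We obtain
\[
2\langle\cJ,ze\rangle=2\sum_i\big\langle\gamma_{z_i}\cJ_i+(p\cdot\nabla)\cJ_i,\nabla_{p_i}\psi\big\rangle\le\Sigma+\|\cJ\|^2_{M^{-1}}+\sum_{i,l}\gamma_{z_i}^{-1}\|\nabla_l\cJ_i\|^2 .
\]
Here we used Young's inequality and the orthogonality of $\cJ_i$ and $(p\cdot\nabla)\cJ_i$. We conclude by~\eqref{eq:hyper}.
\end{proof}

\subsection{Equilibrium estimates uniform in the volume}\label{ss:static}

\begin{lemma}\label{lem:apriori}
The following statements hold for real functions $g$.
\begin{enumerate}
\item[(i)] If $g$ is bounded, then $\E Q(g)^2\le C\rho_0\|g\|_2^2$ and $\E Q(g)^4\le C(\rho_0\|g\|_2^2)^2+C\rho_0\|g\|_4^4$.
\item[(ii)] If $g$ is a trigonometric polynomial of mean zero, then $\E e^{Q(g)}\le\exp\big(\frac12\int_*|\hat g|^2/\hat U\big)$.
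\item[(iii)] If $g$ is a Coulomb kernel, then $\E e^{tQ(g)}\le e^{C(t)\kappa}$ for $t\in\R$, and $Q(g)=\cO_4(\kappa^{1/2})$. In particular, $\rho=\rho_0(1+O(\kappa))$, and $e^{t\Phi(y)}$ and $W_{x_1\dots x_m}$ are tame.
\item[(iv)] If $|g|\le C$, $\rho_0\|g\|_1\lesssim\kappa^r$ and $F(x;X)=\cO_1(\kappa^s)$ with $r,s\ge0$, then
\[
\sum_jg(q_j)F(x_j;X\setminus x_j)=\cO_1(\kappa^{r+s}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi$ be the smooth centred Gaussian field on $\T$ with covariance $U$. Put $\zeta'=\zeta e^{U(0)/2}$, and note that $\zeta'\le C\rho_0$. The Gaussian average of $\prod_j\zeta'e^{\mathrm iz_j\phi(q_j)}$ is $\zeta^Ne^{-H}$. Let $[\,\cdot\,]$ denote expectation under the probability measure whose density, with respect to the law of $\phi$, is proportional to $\exp(2\zeta'\int\cos\phi)$. Summing over configurations gives the sine-Gordon identity
\begin{equation}\label{eq:sg}
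\E\prod_j\big(1+h_{z_j}(q_j)\big)=\Big[\exp\Big(\zeta'\int(h_+e^{\mathrm i\phi}+h_-e^{-\mathrm i\phi})\Big)\Big]
\end{equation}
for bounded complex $h_\pm$. Write $A(g)=2\zeta'\int g\cos\phi$ and $S(g)=2\zeta'\int g\sin\phi$.

\emph{Statement (i).} Use~\eqref{eq:sg} first with $h_z=-\mathrm iztg$, and then with $h_z=t^2g^2/2$. This gives
\[
[e^{tS(g)}]=\E\prod_j(1-\mathrm iz_jtg(q_j))\le\E\prod_j\big(1+\tfrac12t^2g(q_j)^2\big)\le\exp(\zeta't^2\|g\|_2^2).
\]
Hence $[S(g)^4]\le C(\rho_0\|g\|_2^2)^2$. The choice $h_z=e^{ztg}-1$ gives
\begin{equation}\label{eq:mgf}
\E e^{tQ(g)}=\big[e^{A(\cosh tg-1)+\mathrm iS(\sinh tg)}\big]\le\exp\Big(2\zeta'\int(\cosh tg-1)\Big).
\end{equation}
Differentiating the identity in~\eqref{eq:mgf} at $t=0$, we find $\E Q(g)^2=[A(g^2)-S(g)^2]$ and
\[
\E Q(g)^4=\big[S(g)^4-6S(g)^2A(g^2)+3A(g^2)^2-4S(g)S(g^3)+A(g^4)\big].
\]
It remains to use $|A(g^m)|\le C\rho_0\|g\|_m^m$, $|S(g^3)|\le C\rho_0\|g\|_2\|g\|_4^2$ and Young's inequality.

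\emph{Statement (ii).} Write $g=U*h$. Completing the square in the energy gives
\[
\E e^{Q(g)}=e^{\frac12\int h\,U*h}\,\big[e^{-\mathrm i\int h\phi}\big].
\]
The last factor has modulus at most one.

\emph{Statement (iii).} Split $g=g_1+g_2$ into the modes with $|k|\le\kappa$ and $|k|>\kappa$. By (ii), $Q(g_1)$ is sub-Gaussian with variance parameter $C\kappa$. The Parseval identity and the Hausdorff--Young inequality give $\|g_2\|_2^2\le C/\kappa$ and $\|g_2\|_4+\|g_2\|_\infty\le C$. Thus $\E Q(g_2)^4\le C\kappa^2$ by (i), and $\E e^{tQ(g_2)}\le e^{C(t)\kappa}$ by~\eqref{eq:mgf}. The Cauchy--Schwarz inequality combines the two parts. Adding a particle changes $Q(g)$ by at most $C$, so tameness follows. The remaining claims are the case $g=U$, together with $\rho=\rho_0\E\cosh\Phi(0)\ge\rho_0$.

\emph{Statement (iv).} The $L^1$ bound is~\eqref{eq:gnz} with $m=1$. For tameness, expand the $p$th power of the sum, group equal indices, and apply~\eqref{eq:gnz}. Each term is $\lesssim(\rho_0\|g\|_1)^m$ for some $m\le p$. The same argument applies after adding finitely many particles.
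\end{proof}

By (iii), bounds of the form $\cO_p(\kappa^s)$ also hold under $\E_0$.

\begin{lemma}\label{lem:moments}
Let $g,h$ be Coulomb kernels and let $v$ be a short kernel.
\begin{enumerate}
\item[(i)] If $g^{\mathrm s}$ is short, then $\E[Q(g)Q(h)]=\rho_0\int_*\hat g\,\overline{\hat h}/(1+a)+\cO(\kappa^2)$.
\item[(ii)] $\E\,\cN(v)^2=\rho_0\|v\|_2^2+\cO(\kappa^2)$ and $\cN(v)=\cO_4(\kappa^{1/2})$.
\item[(iii)] If $\int v=0$, then $\E[\cN(v)Q(g)Q(h)]=\cO(\kappa^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Statement (i).} We have $Q(g)=Q(g^{\mathrm s})+\rho_0\int g^{\mathrm s}\Phi$. Applying~\eqref{eq:gnz} to the sum $Q(g^{\mathrm s})$ gives
\[
\E[Q(g)Q(h)]=\rho\int g^{\mathrm s}h-\rho_0\int g^{\mathrm s}(y)\,\E\big[(\sinh\Phi(y)-\Phi(y))\,Q(h)\big]\m y .
\]
The last expectation is $\cO(\kappa^2)$ by Lemma~\ref{lem:apriori}(iii) and H\"older's inequality. Replacing $\rho$ by $\rho_0$ costs $\cO(\kappa^2)$, by~\eqref{eq:short}.

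\emph{Statement (ii).} By~\eqref{eq:gnz}, the $m$-point correlation function of the positions is $\rho^{(m)}=\zeta^m\sum_{z_1,\dots,z_m}\E W_{x_1\dots x_m}$. Let $\mathcal C(y)=\E[\Phi(0)\Phi(y)]$, which is $\cO(\kappa)$. Odd moments of $\Phi$ vanish, so
\[
\E e^{-\sum_rz_r\Phi(y_r)}=1+\frac m2\,\mathcal C(0)+\sum_{r<s}z_rz_s\,\mathcal C(y_r-y_s)+\cO(\kappa^2).
\]
Expand also $\exp(-\sum_{r<s}z_rz_sU(y_r-y_s))$ to first order. The terms linear in $z_rz_s$ disappear on summing over the charges. Since $|U|+|\mathcal C|+\kappa\lesssim\omega$, comparison with the case $m=1$ yields
\[
\rho^{(m)}(y_1,\dots,y_m)=\rho^m+\cO\Big(\rho_0^m\sum_{r<s}\omega(y_r-y_s)^2\Big).
\]
Each moment of $\sum_jv(q_j)$ is a finite sum of integrals of some $\rho^{(m)}$ against a tensor product of powers of $v$. These powers are short kernels. By~\eqref{eq:short}, each moment differs by $\cO(\kappa^2)$ from its value for a Poisson process of intensity $\rho$. The same holds for centred moments, as $\rho\int v=\cO(1)$. The second and fourth centred Poisson moments are $\rho\|v\|_2^2\lesssim\kappa$ and $3(\rho\|v\|_2^2)^2+\rho\|v\|_4^4\lesssim\kappa^2$.

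\emph{Statement (iii).} By~\eqref{eq:gnz} and $\int v=0$, the expectation equals
\[
\rho_0\int v\;\E\Big[(\cosh\Phi-1)\,Q(g)Q(h)-\sinh\Phi\,\big(g\,Q(h)+h\,Q(g)\big)+gh\cosh\Phi\Big]\m y,
\]
where $v,g,h,\Phi$ outside $Q$ are evaluated at $y$. The inner expectation is $\cO(\omega(y)^2)$, and~\eqref{eq:short} applies.
\end{proof}

The next lemma replaces sums over particles by integrals. We apply it in particular to
\[
T(g)=\sum_{j:\,z_j=+}g(q_j)\,e^{\Phi_j}.
\]

\begin{lemma}\label{lem:replace}
Let $g$ be a short kernel, and let $F(x;X)=\cO_4(\kappa^{1/2})$ uniformly in $x=(y,z)$. Assume that $\big(F(x;X\cup x')-F(x;X)\big)/\omega(y-y')$ is tame, uniformly in $x$ and $x'=(y',z')$. Then
\[
\sum_jg(q_j)F(x_j;X\setminus x_j)=\zeta\int g(y)F(x;X)\m x+\cO_2(\kappa).
\]
In particular, if $\int g=0$, then
\begin{equation}\label{eq:T}
2T(g)=\cN(g)+Q(g+\rho_0U*g)+\cO_2(\kappa).
\end{equation}
\end{lemma}

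\begin{proof}
The sum and the integral are tame. Apply Lemma~\ref{lem:innov} to $h=gF$, and note that $|W_xW_{x'}-W_{xx'}|\le C\omega(y-y')W_xW_{x'}$. The three terms in~\eqref{eq:innov} are bounded, in the sense of $\lesssim$, by
\[
\kappa\rho_0\|g\|_2^2,\qquad\rho_0^2\iint|g(y)g(y')|\,\omega(y-y')^2,\qquad\kappa\rho_0^2\iint|g(y)g(y')|\,\omega(y-y').
\]
Each is $\cO(\kappa^2)$ by~\eqref{eq:short}. Hence the sum equals $\zeta\int gW_xF\m x+\cO_2(\kappa)$. We may drop $W_x$, because $(W_x-1)F=\cO_2(\kappa)$ and $\rho_0\|g\|_1\lesssim1$.

For~\eqref{eq:T}, take $F=\mathbf 1_{z=+}(e^{\Phi(y)}-1)$. Then use $e^\Phi-1=\Phi+\cO_2(\kappa)$ and $\int g\Phi=Q(U*g)$.
\end{proof}

\subsection{A trial gradient and an exactly divergence-free flow}\label{ss:flow}

Fix a smooth radial function $\vartheta\colon\R^3\to[0,1]$, equal to $0$ for $|k|\le1$ and to $1$ for $|k|\ge2$. Let $\lambda\in[\kappa^2,\kappa]$ and $\vartheta_\lambda=\vartheta(\cdot/\lambda)$. Define even vector fields $b,c$ on $\T$, of mean zero, by
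\[
\hat b=\vartheta_\lambda\,\frac{\hat U}{2+a}\,P_ke,\qquad \hat c=-\vartheta_\lambda\,\hat U\,P^\perp_ke .
\]
Then $\nabla\cdot c=0$, and $b=\nabla\chi$ for an odd function $\chi$. The trial function is $f=\sum_{i\ne j}z_j\chi(q_i-q_j)$. Its gradient is $\nabla_if=\sum_{j\ne i}(z_j-z_i)b(q_i-q_j)$, so $Y=ze+\nabla f$ is given by
\[
Y_i=z_i\big(e+B(X^{(i)})\big),\qquad B=Q(b)-\cN(b).
\]
The trial flow is
\[
J_i=z_iJ(X^{(i)}),\qquad J=e^{\Phi(0)}\big(e+Q(c)-2T(b)\big).
\]

\begin{lemma}\label{lem:flow}
The following statements hold, uniformly in $\lambda$.
\begin{enumerate}
\item[(i)] For any constants $d_\pm$, the field $(d_{z_i}J_i)_{i\le N}$ is a flow.
\item[(ii)] $\E_0|e+B|^2=1-\frac{2-\sqrt2}6\,\ell\kappa+O(\lambda+1/L)+\cO(\kappa^2)$.
\item[(iii)] $\E_0|J-e-B|^2\le C\lambda+\cO(\kappa^2)$.
\item[(iv)] $L^{-3}\,\E\sum_{i,l}|\nabla_lJ_i|^2\lesssim\rho\kappa^2$.
\end{enumerate}
\end{lemma}

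\begin{proof}
\emph{Statement (i).} Each exponential factor in $J_i$ removes the interactions of one particle from $H$:
\[
z_ie^{-H}J_i=e^{-H(X\setminus x_i)}\Big(e+z_i\sum_{j\ne i}z_jc(q_i-q_j)\Big)-2\sum_{j\ne i:\,z_j=z_i}e^{-H(X\setminus\{x_i,x_j\})}\,b(q_i-q_j).
\]
The first term is divergence-free in $q_i$. The divergence in $q_i$ of the $j$th summand of the second term is antisymmetric in $(i,j)$, because $\nabla\cdot b$ is odd. Hence the divergences sum to zero within each species.

\emph{Statement (ii).} Write $\Phi=\Phi(0)=Q(U)$. Both $\Phi$ and $B$ are $\cO_4(\kappa^{1/2})$, and $\E B=0$. Taylor expansion gives
\[
\E\big[e^{-\Phi}(2e\cdot B+|B|^2)\big]=\E\big[-2\Phi\,e\cdot B+|B|^2\big]+\E\big[\Phi^2e\cdot B-\Phi|B|^2\big]+\cO(\kappa^2).
\]
By charge symmetry, the second expectation on the right equals $\E[-\Phi^2e\cdot\cN(b)+2\Phi\,Q(b)\cdot\cN(b)]$. This is $\cO(\kappa^2)$ by Lemma~\ref{lem:moments}(iii). In the first expectation, $Q$ and $\cN$ are uncorrelated. By Lemma~\ref{lem:moments}(i)--(ii), it equals, up to $\cO(\kappa^2)$,
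\[
\rho_0\int_*\Big(-\frac{2\hat U\,e\cdot\hat b}{1+a}+\frac{2+a}{1+a}|\hat b|^2\Big)=-\frac{\rho_0}3\int_*\frac{(2\vartheta_\lambda-\vartheta_\lambda^2)\,\hat U^2}{(1+a)(2+a)} .
\]
The factor $1/3$ comes from the cubic symmetry of the lattice. Replacing $\vartheta_\lambda$ by $1$ costs at most $\int_*\hat U\,\mathbf 1_{|k|\le2\lambda}\le C\lambda$. We conclude by Lemma~\ref{lem:sums} and $\rho_0/\rho=1+O(\kappa)$.

\emph{Statement (iii).} By~\eqref{eq:T}, $Q(c)-2T(b)=B'+\cO_2(\kappa)$, where
\[
B'=Q(c-b-\rho_0U*b)-\cN(b)=\cO_4(\kappa^{1/2}).
\]
Therefore $J=e+\Phi e+B'+\cO_2(\kappa)$. The terms $\cN(b)$ in $B'$ and $B$ cancel, and
\[
J-e-B=Q(g)+\cO_2(\kappa),\qquad g=Ue+c-2b-\rho_0U*b .
\]
By the choice of $b$ and $c$,
\[
\hat g=\hat Ue+\hat c-(2+a)\hat b=(1-\vartheta_\lambda)\,\hat Ue .
\]
Lemma~\ref{lem:apriori}(ii) gives $\E|Q(g)|^4\le C\lambda^2$. Hence $\E_0|Q(g)|^2\le C\lambda$ by the Cauchy--Schwarz inequality.

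\emph{Statement (iv).} We use~\eqref{eq:palm}. Moving $q_i$ translates $X^{(i)}$, which leaves every $\Phi_j$ unchanged. So the term $l=i$ is bounded by a tame multiple of
\[
|Q(\nabla U)|^2+|Q(\nabla c)|^2+|T(\nabla b)|^2 .
\]
The first two terms are $\cO_1(\kappa^2)$ by Lemma~\ref{lem:apriori}(i) and Lemma~\ref{lem:kernels}. So is the third, since~\eqref{eq:gnz} bounds its mean by $C\rho_0\|\nabla b\|_2^2+C(\rho_0\|\nabla b\|_1)^2$.

For the terms $l\ne i$, put $\Gamma(y)=\sum_l(|\nabla U|^2+|\nabla c|^2)(q_l-y)$. This is $\cO_1(\kappa^2)$ by Lemma~\ref{lem:apriori}(iv). The sum of $|\nabla_lJ|^2$ over the particles of $X$ is at most a tame multiple of $\Gamma(0)+\sum_l|\nabla_lT(b)|^2$. Let $\Gamma_j$ denote $\Gamma(q_j)$ computed from $X\setminus x_j$. The product rule and the Cauchy--Schwarz inequality give
\[
\sum_l|\nabla_lT(b)|^2\le C\sum_je^{2\Phi_j}\big(|\nabla b(q_j)|^2+|b(q_j)|^2|\nabla\Phi_j|^2\big)+C\,T(|b|)\sum_j|b(q_j)|\,e^{\Phi_j}\Gamma_j .
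\]
Since $T(|b|)$ is tame and $|\nabla\Phi(y)|^2=\cO_1(\kappa^2)$, each term is $\cO_1(\kappa^2)$ by Lemma~\ref{lem:apriori}(iv).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

By the \emph{average} of a quantity we mean its grand canonical expectation divided by $\rho L^3$. Thus the average of $\Sigma$ is $\sigma/\rho$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Take $\lambda=\kappa^2$ and $\cJ_i=D_{z_i}J_i$. This is a flow by Lemma~\ref{lem:flow}(i). Averaging Lemma~\ref{lem:var} and using~\eqref{eq:palm}, we obtain
\[
0\le\bar D\,\E_0|e+B|^2-\frac\sigma\rho\le\bar D\,\E_0|J-e-B|^2+\frac C{\rho L^3}\,\E\sum_{i,l}|\nabla_lJ_i|^2 .
\]
The right-hand side is $\cO(\kappa^2)$ by Lemma~\ref{lem:flow}(iii)--(iv). The claim follows from Lemma~\ref{lem:flow}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Fix $K\ge1$ and take $\lambda=\kappa/K$, with $\kappa\le1/K$. In this proof, the constants in $\cO$ and $\cO_p$ may depend on $K$, while $C$ and $O$ do not.

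By cubic symmetry and Lemma~\ref{lem:sums}, the diagonal blocks of $M$ are $D^L_{z_i}I$, with $D_\pm^L=D_\pm+O(1/L)$. Split $\sR=\sR_1+\sR_2$, where $\hat\sR_2=\vartheta_\kappa\hat\sR$. Then $|\sR_1(0)|\le C\kappa$, and $\sR_2$ is a short kernel. Both have non-negative symbols. Hence the matrix $M_1=(\sR_1(q_i-q_j))_{i,j}$ satisfies $0\le M_1\le M$, and also $M\ge C^{-1}I$. We have
\begin{equation}\label{eq:MY}
(MY)_i=D^L_{z_i}Y_i+u_i+V_i+(M_1\nabla f)_i-\sR_1(0)\nabla_if,
\end{equation}
where
\[
u_i=\sum_{j\ne i}z_j\sR(q_i-q_j)e,\qquad V_i=\sum_{j\ne i}\sR_2(q_i-q_j)\nabla_jf .
\]
Note that $u_i=z_iu(X^{(i)})$ with $u=Q(\sR e)=\cO_4(\kappa^{1/2})$. We first show that the solvent motion caused by $\nabla f$ is negligible.

\emph{Step 1: the average of $\sum_i|V_i|^2$ is $\cO(\kappa^2)$.} We have $V_i=z_iV(X^{(i)})$, where
\[
V=\sum_j\sR_2(q_j)\big(F(x_j;X\setminus x_j)+(1-z_j)b(q_j)\big),\qquad F(y,z;X)=\sum_l(z_l-z)\,b(y-q_l).
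\]
The function $F$ satisfies the hypotheses of Lemma~\ref{lem:replace}. It is a gradient in $y$ and $\sR_2$ is divergence-free, so $\int\sR_2F\m y=0$. The part of $V$ containing $F$ is therefore $\cO_2(\kappa)$. The other part is tame. By~\eqref{eq:gnz} and~\eqref{eq:short}, its second moment is at most $C(\rho_0\int|b|\omega)^2+C\rho_0\int|b|\omega^2\lesssim\kappa^2$.

\emph{Step 2: the average of $\nabla f\cdot M_1\nabla f$ is $\cO(\kappa^2)$.} We write the forces $\nabla_if$ as the divergence of a stress. Let $G$ be the centred Gaussian density on $\R^3$ with covariance $\kappa^{-2}I$. Since $\hat\sR_1\le C\hat G^2P^\perp_k/|k|^2$,
\[
\nabla f\cdot M_1\nabla f\le C\sup_v\Big(\sum_i\nabla_if\cdot\tilde v(q_i)\Big)^2,\qquad\tilde v=G*v,
\]
where $v$ ranges over periodic divergence-free fields with $\|\nabla v\|_2=1$. As $b$ is even,
\[
\sum_i\nabla_if\cdot\tilde v(q_i)=\sum_jz_j\,\cN^{j}\Big(b(\cdot-q_j)\cdot\big(\tilde v(\cdot)-\tilde v(q_j)\big)\Big),
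\]
where $\cN^j$ is computed from $X\setminus x_j$. The centring in $\cN^j$ has no effect here, because $b$ is a gradient and $\tilde v$ is divergence-free.

Let $b_\infty$ be the Schwartz function on $\R^3$ with the same symbol as $b$. Let $\mathsf k(y',y)$ be the periodisation, in both variables, of
\[
b_\infty(y'-y)\otimes(y'-y)\int_0^1G\big(y+t(y'-y)\big)\m t .
\]
The fundamental theorem of calculus gives
\[
\sum_i\nabla_if\cdot\tilde v(q_i)=\int_\T\Theta:\nabla v,\qquad\Theta(y)=\sum_jz_j\,\cN^j\big(\mathsf k(\cdot-y,q_j-y)\big).
\]
By translation invariance, the average we seek is at most $C\rho^{-1}\E|\Theta(0)|^2$.

Let $g$ be the periodisation of $\kappa(1+\kappa|y|)^{-4}$. It is a short kernel with $0<g\le C\kappa$. If $y''$ lies on the segment from $y$ to $y'$, then $1+\kappa|y|$ and $1+\kappa|y'|$ are both at most $(1+\kappa|y'-y|)(1+\kappa|y''|)$. So Lemma~\ref{lem:kernels}(iii) yields $|\mathsf k(y',y)|\le C(K)\,\kappa\,g(y')g(y)$. It follows from Lemma~\ref{lem:moments}(ii) that
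\[
F(y,z;X)=\frac{z\,\cN(\mathsf k(\cdot,y))}{\kappa\,g(y)}
\]
is $\cO_4(\kappa^{1/2})$. Adding a particle changes it by at most $C(K)\kappa$, and $\sum_zF=0$. Lemma~\ref{lem:replace} gives $\Theta(0)=\kappa\,\cO_2(\kappa)$, and so $\rho^{-1}\E|\Theta(0)|^2\lesssim\kappa^2$.

\emph{Step 3: the gap between the two bounds.} Set $\cJ_i=D^L_{z_i}J_i+e^{z_i\Phi_i}u_i$. This is a flow, by Lemma~\ref{lem:flow}(i) and because $e^{-H(X\setminus x_i)}u_i$ is divergence-free in $q_i$. By~\eqref{eq:MY},
\[
(\cJ-MY)_i=D^L_{z_i}(J_i-Y_i)+(e^{z_i\Phi_i}-1)u_i-V_i+\sR_1(0)\nabla_if-(M_1\nabla f)_i .
\]
For the first four terms we use $M^{-1}\le CI$, together with Lemma~\ref{lem:flow}(iii), the bound $(e^{\Phi(0)}-1)u=\cO_2(\kappa)$, and Step 1. For the last term we use $M_1M^{-1}M_1\le M_1$ and Step 2. Thus the average of $\|\cJ-MY\|^2_{M^{-1}}$ is at most $C\kappa/K+\cO(\kappa^2)$.

\emph{Step 4: the value of the upper bound.} Expanding the quadratic form gives
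\[
Y\cdot MY=\sum_i\Big(D^L_{z_i}|Y_i|^2+(z_ie+2\nabla_if)\cdot u_i+\nabla_if\cdot\big(V_i-\sR_1(0)\nabla_if\big)\Big)+\nabla f\cdot M_1\nabla f .
\]
By Steps 1 and 2, its average is
\[
\bar D\,\E_0|e+B|^2+\E_0[e\cdot u]+2\,\E_0[B\cdot u]+O(1/L)+\cO(\kappa^{3/2}).
\]
Charge symmetry gives $\E_0[B\cdot u]=\E[Q(b)\cdot Q(\sR e)]+\cO(\kappa^{3/2})$. This is $\cO(\kappa^{3/2})$ by Lemma~\ref{lem:moments}(i), since $\hat b\cdot\hat\sR e=0$. Similarly, by Lemmas~\ref{lem:moments}(i) and~\ref{lem:sums},
\begin{align*}
\E_0[e\cdot u]&=-\E[Q(U)\,Q(e\cdot\sR e)]+\cO(\kappa^{3/2})=-\frac1{6\pi\ell\eta}\int_*\frac{a\hat U}{1+a}+\cO(\kappa^{3/2})\\
&=-\frac\kappa{6\pi\eta}+O(1/L)+\cO(\kappa^{3/2}).
\end{align*}
Lemma~\ref{lem:var}, Lemma~\ref{lem:flow}(ii) and Step 3 now give the asserted formula with error $O(\kappa/K+1/L)+\cO(\kappa^{3/2})$. Divide by $\kappa$, let $\kappa\to0$ and $\kappa L\to\infty$, and then let $K\to\infty$.
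\end{proof}

\section{Proof of Theorem~\ref{thm:fluct}}

For a pair $g=(g^+,g^-)$ of Schwartz functions, write $\xi^\kappa_t(g)=\sum_z\xi_t^{z,\kappa}(g^z)$ and
\[
(\mathsf Ag)^z=D_z\Delta g^z-\frac z2\,(D_+g^+-D_-g^-).
\]
Conjugation by $\mathrm{diag}(D_\pm^{1/2})$ turns the symbol of $\mathsf A$ into a symmetric matrix bounded above by $-\min(D_\pm)|k|^2$. Hence $e^{t\mathsf A}$ preserves Schwartz functions, $\|e^{t\mathsf A}g\|_2\to0$ as $t\to\infty$, and $\int_0^\infty\|\nabla e^{t\mathsf A}g\|_2^2\m t<\infty$. The stationary solution of~\eqref{eq:linDK} in the statement is
\begin{equation}\label{eq:stationary}
\xi_t(g)=\sum_z\sqrt{D_z}\int_{-\infty}^t\int_{\R^3}\nabla(e^{(t-s)\mathsf A}g)^z\cdot\mathcal W^z(\mathrm ds,\mathrm dy).
\end{equation}
The estimates in Steps 1--3 are uniform over bounded sets of Schwartz functions.

\emph{Step 1: a corrected test function.} We use the same weights as in the trial flow. Put
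\[
Z_i=D_{z_i}e^{z_i\Phi_i}\nabla g_\kappa^{z_i}(q_i),\qquad\mathcal G=\sum_ig^{z_i}_\kappa(q_i)+Z\cdot p .
\]
By~\eqref{eq:gnz}, $\E(Z\cdot p)^2\le Cn\kappa^2$. By~\eqref{eq:AZ},
\begin{gather*}
\mathcal L\mathcal G=\kappa^2\sum_iD_{z_i}e^{z_i\Phi_i}(\Delta g^{z_i})_\kappa(q_i)+\Psi,\\
\Psi=\sum_i(1-e^{z_i\Phi_i})\,p_i\cdot\nabla g^{z_i}_\kappa(q_i)+(p\otimes p-I):\nabla Z .
\end{gather*}
The kernel $\kappa(\Delta g^z)_\kappa$ is short and has mean zero. Moreover, $a(k)|k|^2=\kappa^2e^{-\ep^2|k|^2}$ for $k\ne0$, and $\kappa L\to\infty$. Hence $\|\rho_0U*(\Delta g^z)_\kappa+g^z_\kappa\|_2^2=o(\kappa^{-3})$. We apply~\eqref{eq:T}, its image under charge reversal, and Lemma~\ref{lem:apriori}(i). They give
\begin{equation}\label{eq:drift}
n^{-1/2}\kappa^{-2}(\mathcal L\mathcal G-\Psi)=\xi^\kappa(\mathsf Ag)+o(1)\qquad\text{in }L^2 .
\end{equation}

\emph{Step 2: the closure error.} Recall from the proof of Lemma~\ref{lem:flow}(iv) that $|\nabla\Phi(y)|^2$ and $\Gamma(y)$ are $\cO_1(\kappa^2)$. Averaging over the momenta and using~\eqref{eq:gnz}, we get
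\[
\E\Psi^2\lesssim\rho_0\big(\kappa\|\nabla g_\kappa\|_2^2+\|\nabla^2g_\kappa\|_2^2\big)\le Cn\kappa^3 .
\]
Let $g$ depend smoothly on time. Since $\Psi$ is a polynomial in $p$ with zero Gaussian mean, there is a polynomial $v$ in $p$ with $-\mathcal Sv=\Psi$ and $\E[v\Psi]\le C\,\E\Psi^2$. We use the forward--backward martingale argument (see~\cite{KLO}). The time-reversed process has generator $\mathcal S-\mathcal A$. Adding It\^o's formulas for $v$ in the two time directions expresses $2\int\Psi\m t$ as the sum of two martingale increments, each of variance $2\int\E[v\Psi]\m t$. For fixed $\tau$, it follows that
\begin{equation}\label{eq:closure}
\E\Big(n^{-1/2}\int_0^{\tau/\kappa^2}\Psi\m t\Big)^2\lesssim\kappa .
\end{equation}

\emph{Step 3: the noise.} In the rescaled time, the martingale part of $n^{-1/2}\mathcal G$ has quadratic variation with rate
\[
2n^{-1}\sum_iD_{z_i}e^{2z_i\Phi_i}\,|(\nabla g^{z_i})_\kappa(q_i)|^2 .
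\]
Replacing the exponentials by $1$ costs $\cO(\kappa^{1/2})$ in $L^1$. The remaining sum has vanishing variance, by Lemmas~\ref{lem:apriori}(i) and~\ref{lem:moments}(ii). Thus the rate converges in $L^1$ to $\sum_zD_z\|\nabla g^z\|_2^2$.

\emph{Step 4: conclusion.} Extend the stationary particle system to negative times. Given times $t_1,\dots,t_m\ge0$ and test pairs $h_1,\dots,h_m$, set $g(s)=\sum_r\mathbf 1_{s<t_r}e^{(t_r-s)\mathsf A}h_r$. Apply It\^o's formula to $n^{-1/2}\mathcal G$, centred as in $\xi^\kappa$, between consecutive times in $\{-\tau,t_1,\dots,t_m\}$. The term $Z\cdot p$ and its derivative in $s$ contribute $O(\kappa)$ in $L^2$. Since $\partial_sg+\mathsf Ag=0$ on each interval, \eqref{eq:drift} and~\eqref{eq:closure} give
\[
\sum_r\xi^\kappa_{t_r}(h_r)=\xi^\kappa_{-\tau}(g(-\tau))+\mathcal M^\kappa+o(1)\qquad\text{in }L^2 .
\]
Here $\mathcal M^\kappa$ is the terminal value of a continuous martingale. By Step 3 and the martingale central limit theorem, it converges in law to a centred Gaussian with variance $\int_{-\tau}^\infty\sum_zD_z\|\nabla g^z(s)\|_2^2\m s$. By Lemmas~\ref{lem:apriori}(i) and~\ref{lem:moments}(ii),
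\[
\limsup\E\,\xi^\kappa_{-\tau}(g(-\tau))^2\le C\|g(-\tau)\|_2^2,
\]
which tends to zero as $\tau\to\infty$. Hence $\sum_r\xi^\kappa_{t_r}(h_r)$ converges in law to $\sum_r\xi_{t_r}(h_r)$, with $\xi$ as in~\eqref{eq:stationary}. The Cram\'er--Wold theorem completes the proof.\qed

\appendix

\section{A variance identity}

The following identity is known in the statistics of point processes; see~\cite{BMP}.

\begin{lemma}\label{lem:innov}
Let $h(x;X)$ be tame. Write $h_x=h(x;X)$, $h_x^{x'}=h(x;X\cup x')$, and
\[
\mathcal I=\sum_jh(x_j;X\setminus x_j)-\zeta\int W_xh_x\m x .
\]
Then
\begin{align}
\E\,\mathcal I^2&=\zeta\int\E[W_xh_x^2]\m x+\zeta^2\iint\E\big[W_{xx'}(h_x^{x'}-h_x)(h_{x'}^x-h_{x'})\big]\m x\m x'\nonumber\\
&\quad+\zeta^2\iint\E\big[(W_xW_{x'}-W_{xx'})\,h_xh_{x'}\big]\m x\m x' .\label{eq:innov}
\end{align}
\end{lemma}

\begin{proof}
By~\eqref{eq:gnz}, the square of the sum has mean $\zeta\int\E[W_xh_x^2]+\zeta^2\iint\E[W_{xx'}h_x^{x'}h_{x'}^x]$. Since $W_x(X)\,W_{x'}(X\cup x)=W_{xx'}(X)$, the product of the sum and the integral term has mean $\zeta^2\iint\E[W_{xx'}h_xh_{x'}^x]$. The square of the integral term has mean $\zeta^2\iint\E[W_xW_{x'}h_xh_{x'}]$. Symmetrising the mixed term in $(x,x')$ and collecting terms gives~\eqref{eq:innov}.
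\end{proof}

\section{Technical lemmas on periodic kernels}\label{app:b}

We first prove~\eqref{eq:short}. The case $m=0$ is the definition. Let $\omega_1(y)=(1+|y|)^{-1}\mathbf 1_{|y|<1/\kappa}$. Then $\omega\le2\kappa+\omega_1$, and $\rho_0\int\omega_1^{m+1}\lesssim\kappa^m$ for $m=0,1,2$. For $m=1,2$, H\"older's inequality gives
\[
\rho_0\int|g|\,\omega(\cdot-y')^m\le C\kappa^m\rho_0\|g\|_1+C\rho_0\int(\kappa\omega_1^m+\omega_1^{m+1})\lesssim\kappa^m .
\]

\begin{lemma}\label{lem:kernels}
The following statements hold, uniformly in $\lambda\in[\kappa^2,\kappa]$.
\begin{enumerate}
\item[(i)] $U$, $\sR$, $b$, $c$, $\rho_0U*b$ and their first derivatives are Coulomb kernels. The first derivatives are bounded in $L^2(\T)$.
\item[(ii)] $U^{\mathrm s}$, $b$, $b^{\mathrm s}$ and $\sR_2$ are short kernels, and $\rho_0\|\nabla b\|_1\le C\kappa$.
\item[(iii)] If $\lambda=\kappa/K$, then $|y|\,|b_\infty(y)|\le C(K)(1+\kappa|y|)^{-8}$ on $\R^3$.
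\end{enumerate}
\end{lemma}

\begin{proof}
Decompose each symbol into smooth pieces supported in $\mu/2\le|k|\le2\mu$, with $\mu\in2^{\mathbb Z}$. Suppose that the derivatives of order $r$ of a piece are bounded by $C(r)A(\mu)\mu^{-r}$. Integration by parts bounds its inverse Fourier transform on $\R^3$ by
\begin{equation}\label{eq:dyadic}
C(m)\,A(\mu)\,\mu^3(1+\mu|y|)^{-m}\qquad\text{for every }m.
\end{equation}
By Poisson summation, the corresponding periodic kernel has $L^1$-norm at most $CA(\mu)$. It vanishes if $\mu<1/L$, and otherwise obeys~\eqref{eq:dyadic} on $\T$ with $m=4$.

All the symbols in (i) and (ii) admit $A(\mu)=\mu^{-2}(1+\mu)^{-2}$. Summing over $\mu$ gives the pointwise bound $C(1+|y|)^{-1}$. The rest of (i) follows from the symbols and the Parseval identity.

For $j=1,2$, the function
\[
\frac{\hat U}{j+a}=\frac{4\pi\ell\,e^{-\ep^2|k|^2}}{j|k|^2+\kappa^2e^{-\ep^2|k|^2}}
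\]
extends smoothly to $k=0$. Its derivatives of order $r$ are bounded by $C(r)(|k|+\kappa)^{-2-r}$. Thus the four kernels in (ii) also admit $A(\mu)=(\mu+\kappa)^{-2}$. For $b$, $b^{\mathrm s}$ and $\sR_2$, only $\mu\ge\kappa^2/2$ contributes, so their $L^1$-norms are at most $C\kappa^{-2}\log(1/\kappa)$. For $U^{\mathrm s}$, we treat the ball $|k|\le2\kappa$ as a single piece, and note that subtracting the mean at most doubles the $L^1$-norm. Finally, $\|\nabla b\|_1\le C\sum_\mu\mu(\mu+\kappa)^{-2}\le C/\kappa$.

For (iii), sum~\eqref{eq:dyadic} with $m=10$ and $A(\mu)=\mu^{-2}$ over $\mu\ge\kappa/(2K)$.
\end{proof}

\begin{lemma}\label{lem:sums}
We have $\int_*\hat U=\ell/(\sqrt\pi\,\ep)+O(1/L)$ and, for $j=1,2$,
\[
\int_*\frac{a\hat U}{j+a}=\frac{\ell\kappa}{\sqrt j}+O\Big(\kappa^2+\frac1L\Big).
\]
Consequently,
\[
\frac{\rho_0}3\int_*\frac{\hat U^2}{(1+a)(2+a)}=\frac{2-\sqrt2}6\,\ell\kappa+O\Big(\kappa^2+\frac1L\Big).
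\]
\end{lemma}

\begin{proof}
The summands are bounded by $C|k|^{-2}$, and their second derivatives by $C|k|^{-4}$. Apply the midpoint rule on the cubes of side $2\pi/L$ centred at the non-zero lattice points. The total error is at most $CL^{-2}\int_{|k|>\pi/L}|k|^{-4}\m k\le C/L$, and the omitted central cube contributes $O(1/L)$. So we may replace $\int_*$ by $(2\pi)^{-3}\int_{\R^3}$, which gives the first formula.

In the second formula, setting $\ep=0$ changes the integrand by a relative amount at most $C\min(1,|k|^2)$, and hence changes the integral by $O(\kappa^2)$. What remains is
\[
\frac{2\ell\kappa^2}{\pi}\int_0^\infty\frac{\mathrm dr}{jr^2+\kappa^2}=\frac{\ell\kappa}{\sqrt j}.
\]
The last formula follows from $\rho_0\hat U^2/((1+a)(2+a))=a\hat U/(1+a)-a\hat U/(2+a)$.
\end{proof}

\end{document}
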